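# Almost nonnegative isotropic curvature without a volume bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the classification of closed manifolds with nonnegative isotropic curvature to manifolds of bounded curvature and diameter whose isotropic curvature is only almost nonnegative on average. No assumption is made on the volume or the fundamental group. Either the manifold admits positive isotropic curvature, or its universal cover is a Euclidean space times a free torus quotient of a torus bundle over a compact symmetric space. Under a quantitative irreducibility assumption, only the manifolds in Seshadri's theorem occur.

## 1. Introduction

Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge4$. Let $\kappa(x)$ be the minimum of the isotropic curvature
$$R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}$$
over orthonormal four-frames at $x$. We write NIC for $\kappa\ge0$ and PIC for $\kappa>0$, and put $\kappa_-=\max(-\kappa,0)$.

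### Known results

Seshadri [Se1] proved that an orientable, locally irreducible closed NIC manifold admits a PIC metric, or is locally symmetric, or is Kähler and biholomorphic to $\mathbb{CP}^{n/2}$, or is quaternionic-Kähler. Brendle [B2] showed that the last case is locally symmetric. Micallef and Wang [MW] treated the reducible case.

Brendle and Tsiamis [BT] classified closed PIC manifolds without nontrivial incompressible space forms in all dimensions, completing work of Hamilton, Chen–Zhu, Brendle [B3] and others. In particular, simply connected ones are standard spheres.

Stability results are known when collapsing is excluded. Examples are the almost quarter-pinching theorem of Petersen and Tao [PTa] and the almost Einstein theorem of [Se2]. Bamler, Cabezas-Rivas and Wilking [BCW, Corollary 3] proved stability for several conditions stronger than NIC. They need a lower volume bound but no upper curvature bound.

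In the collapsed case new manifolds appear [HST, Lo]. Lott asked whether every simply connected manifold with almost nonnegative curvature operator is diffeomorphic to a torus bundle over a compact symmetric space. The noncollapsed case is settled in [BCW].

### New results

With $D=\operatorname{diam}M$, consider the condition
$$D^2|\sec|\le\Lambda,\qquad \frac{D^2}{\operatorname{vol}M}\int_M\kappa_-\le\varepsilon. \tag{$H_{\Lambda,\varepsilon}$}$$
Every closed NIC manifold satisfies it for some $\Lambda$ and all $\varepsilon$.

Let $X=\prod X_\alpha$ be a compact simply connected symmetric space, possibly a point, with irreducible factors $X_\alpha$. Put $\hat X=\prod\hat X_\alpha$. Here $\hat X_\alpha$ is the simply connected principal circle bundle over $X_\alpha$ if $X_\alpha$ is Hermitian, and $\hat X_\alpha=X_\alpha$ otherwise.

A **model** is a manifold $\hat X/T$, where $T$ is a torus of dimension at most $b_2(X)$ that acts freely and preserves a homogeneous metric on $\hat X$.

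**Theorem A.** *For $n\ge4$ and $\Lambda>0$ there is $\varepsilon>0$ such that every closed $(M^n,g)$ satisfying $(H_{\Lambda,\varepsilon})$ has one of the following properties:*

1. *$M$ admits a PIC metric.*
2. *The universal cover $\tilde M$ is diffeomorphic to $\mathbb R^l\times(\hat X/T)$ for some $l\ge0$ and some model $\hat X/T$.*

Call $M$ **$\delta$-irreducible** if $D\sup|\nabla\Pi|\ge\delta$ for every smooth field $\Pi\ne0,\mathrm{id}$ of orthogonal projections on $T\tilde M$. By Arzelà–Ascoli, every closed locally irreducible manifold is $\delta$-irreducible for some $\delta>0$.

**Theorem B.** *For $n\ge4$ and $\Lambda,\delta>0$ there is $\varepsilon>0$ such that every closed $\delta$-irreducible $(M^n,g)$ satisfying $(H_{\Lambda,\varepsilon})$ either admits a PIC metric or is diffeomorphic to a locally irreducible, locally symmetric space of compact type.*

Up to diffeomorphism, this is Seshadri's list under a weaker hypothesis. Metric rigidity cannot persist, since the hypothesis allows small perturbations of the metric.

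**Corollary C.** *If $M$ in Theorem A is simply connected, then it is diffeomorphic to a model and admits nonnegative sectional curvature. A closed simply connected $M^n$ with $b_2(M)=0$ admits metrics satisfying $(H_{\Lambda,\varepsilon})$ for some fixed $\Lambda$ and all $\varepsilon>0$ if and only if it is diffeomorphic to some $\hat X$.*

So under an upper curvature bound, Lott's question has a positive answer when $b_2=0$, and in general a positive answer up to a torus quotient. The quotient cannot be omitted.

**Proposition D.** *There is a closed simply connected $7$-manifold that is not homotopy equivalent to a torus bundle over a compact symmetric space, but has metrics of uniformly bounded curvature and diameter with curvature operator at least $-\varepsilon$, for every $\varepsilon>0$.*

With a lower volume bound, Theorems A and B would follow from the known classification and the compactness argument of [PTa]. Our contribution is the collapsed case, where the limit is only a transverse metric on a foliation whose leaves need not be closed. We add to this metric the squares of primitives of its Kähler forms. This gives a Riemannian metric on a closed simply connected manifold, to which de Rham's theorem applies.

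The holonomy argument follows [BS2, Se1]. The use of universal torus bundles comes from Petrunin and Tuschmann [PTu], and fibering by harmonic one-forms goes back to Yamaguchi [Y].

## 2. Preliminaries

We pass to subsequences and discard finitely many terms without comment.

### Quoted results

**(Q1)** The NIC cone is preserved by Hamilton's ODE $\dot R=Q(R)$ [BS1, N]. For a NIC Ricci flow on an open time interval, the set of four-frames with zero isotropic curvature is invariant under parallel transport at each time [BS2]. The proof in [BS2] applies Bony's maximum principle on the frame bundle. It is local and does not use completeness.

**(Q2)** NIC implies $\mathrm{scal}\ge0$, and a Ricci-flat NIC metric is flat. In even dimensions, NIC implies that the Weitzenböck curvature term on two-forms is nonnegative [MW].

**(Q3)** Let $N$ be closed. If $\dim N=3$ and $\mathrm{Ric}>0$, or if $\dim N\ge4$ and $N\times\mathbb R$ is PIC, then the normalized Ricci flow converges to constant positive curvature [Ha, B1].

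**(Q4)** A closed Einstein NIC manifold is locally symmetric [B2].

**(Q5)** A closed simply connected Sasaki manifold of dimension $2m+1\ge5$ with positive transverse orthogonal bisectional curvature is a weighted Sasaki sphere [HS; Hu, Theorem 1.1]. In particular, its cone is biholomorphic to $\mathbb C^{m+1}\setminus\{0\}$, with the radial field corresponding to a diagonal linear field with positive weights.

**(Q6)** Let $M^d$ be closed with $\mathrm{Ric}\ge-1$. If $\operatorname{diam}M\le\epsilon(d)$, then $\pi_1M$ has a nilpotent subgroup of index at most $C(d)$. If $\operatorname{diam}M\le D$ and $\pi_1M$ is finite, then $\operatorname{diam}\tilde M\le C(d,D)$ [KW].

**(Q7)** Consider a transversely oriented Riemannian foliation with minimal leaves on a closed oriented manifold. Each basic cohomology class has a unique representative that is harmonic for the transverse metric, and the usual Bochner argument applies to it [EH, KT].

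### Collapsing with bounded curvature

A sequence of closed connected oriented $d$-manifolds $(M_i,g_i)$ is **regular** if the diameters and each $|\nabla^j\mathrm{Rm}|$ are uniformly bounded. We use as charts the exponential maps on a small ball of fixed radius in $\mathbb R^d$. Bounds and convergence in $C^\infty$ refer to these charts. A **local limit** $B$ is a smooth limit of the pulled-back metrics on this ball.

Let $F_i$ be the oriented orthonormal frame bundle with its canonical metric. The theory of Fukaya [F] and Cheeger–Fukaya–Gromov [CFG, §§2–4] gives the following.

**(C1)** There are a closed Riemannian $SO(d)$-manifold $Y$ and equivariant fibre bundles $\phi_i:F_i\to Y$. The fibres are connected nilmanifolds, possibly points, with diameters tending to zero. The $\phi_i$ are $o(1)$-Riemannian submersions and are bounded in $C^\infty$.

**(C2)** The fibres are the orbits of a locally constant sheaf of nilpotent Lie algebras of vector fields commuting with $SO(d)$. There are metrics $\hat g_i$ on $F_i$, invariant under this sheaf and under $SO(d)$, that differ from the canonical metrics by $o(1)$ in $C^\infty$.

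**(C3)** On the frame bundle of each local limit $B$, the $\phi_i$ converge to a submersion $\phi$ to $Y$. Its vertical spaces are spanned by the lifts of a nilpotent Lie algebra $\mathfrak n$ of Killing fields on $B$. Two frames of local limits with the same image in $Y$ are related by a local isometry that commutes with $\phi$, and hence respects $\mathfrak n$.

A tensor field on the local limits is **invariant** if these local isometries preserve it. Equivalently, it is an equivariant map from $Y$ to a tensor space. Composing with $\phi_i$ **transfers** it to tensor fields on $M_i$ that converge to it smoothly in charts. Invariant functions attain their maxima, because $Y$ is compact.

A finite set of local choices, such as the orderings of de Rham factors, defines a finite equivariant cover of $Y$. So such a choice becomes invariant after we pass to covers of $M_i$ of bounded degree.

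**Lemma 1.** *There is a smooth positive probability measure $\mu$ on $Y$ such that $\int\operatorname{div}V\,d\mu=0$ for every invariant vector field $V$. If $u$ is an invariant function with $\int u\,d\mu=0$, then $\Delta f=u$ has an invariant solution.*

*Proof.* By (C2), $\phi_i:(F_i,\hat g_i)\to(Y,h_i)$ is a Riemannian submersion with basic mean curvature, for some metric $h_i$. Let $\mu_i$ be the push-forward of normalized volume. On functions pulled back from $Y$, the Laplacian of $\hat g_i$ is the weighted Laplacian of $(Y,h_i,\mu_i)$.

By (C1), $h_i$ and the logarithm of the density of $\mu_i$ are bounded in $C^\infty$, so they converge. Hence $\Delta$ acts on invariant functions as the weighted Laplacian of the limit $(Y,h,\mu)$. Solving on $Y$ and averaging over $SO(d)$ gives $f$. For the first assertion, transfer $V$ and use the divergence theorem on $M_i$. ∎

## 3. The local limits

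"Holonomy" means the holonomy of every sufficiently small ball. We use four kinds of irreducible factor $N$:

- **(F1)** a surface of positive curvature;
- **(F2)** $\dim N\ge3$, holonomy $SO(\dim N)$, and $N\times\mathbb R$ is PIC;
- **(F3)** $\dim N=2m\ge4$, holonomy $U(m)$, NIC, and positive orthogonal bisectional curvature;
- **(F4)** $\dim N\ge4$, Einstein with positive constant, NIC, and either locally symmetric or of holonomy $Sp(m)Sp(1)$.

Each kind has nonnegative Weitzenböck term on two-forms. For surfaces the term vanishes. Otherwise apply (Q2) to $N$ or to $N\times\mathbb R$, noting that an odd-dimensional factor (F4) is locally symmetric with nonnegative curvature operator.

A regular sequence has **type I, II or III** if its local limits have, locally, the following form:

- **I.** A single factor (F3).
- **II.** $\mathbb R^a\times N_1\times\dots\times N_p$, where each $N_\alpha$ is of one of the four kinds and has $\mathrm{Ric}>0$.
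- **III.** $\Sigma\times N$, where $\Sigma$ is a negatively curved surface and $N$ is of one of the four kinds with $\mathrm{Ric}>0$.

In types I and II, the Weitzenböck term on two-forms is nonnegative. Indeed, on the mixed two-forms of a product it is the sum of the Ricci operators of the two factors.

Now let $(M_i^n,g_i)$ be oriented, of diameter $1$, and satisfy $(H_{\Lambda,\varepsilon_i})$ with $\varepsilon_i\to0$. The Ricci flows $g_i(t)$ exist with uniformly bounded curvature on an interval $[0,\tau(n,\Lambda)]$. Fix $t_0\in(0,\tau)$. By Shi's estimates, $(M_i,g_i(t_0))$ is regular.

**Proposition 2.** *Either $g_i(t_0)$ is PIC, or finite covers of the $M_i$ carry metrics forming a regular sequence of type I, II or III. If the local limits of $g_i(t_0)$ are irreducible and $g_i(t_0)$ is not PIC, then these limits are of kind (F3) or (F4).*

*Proof.* **Step 1: the limits are NIC.** Let $\pi$ be the nearest-point projection onto the NIC cone, and put $\Phi(R)=|R-\pi R|^2$. This function is convex, $C^{1,1}$ and $O(n)$-invariant. By (Q1) and the curvature bound,
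$$d\Phi_R(Q(R))\le2\langle R-\pi R,\,Q(R)-Q(\pi R)\rangle\le C\Phi(R).$$
Convexity and integration by parts give $\int d\Phi_R(\Delta R)\le0$. Thus $\frac d{dt}\int\Phi(R)\le C\int\Phi(R)$.

Initially $\Phi(R)\le C\kappa_-$, so the average of $\Phi(R)$ tends to zero at every time. For $t>0$ these functions are uniformly Lipschitz, so Bishop–Gromov gives $\sup\Phi(R)\to0$.

Each local limit is therefore an interior time slice of a local NIC Ricci flow. It is real analytic [K], so its holonomy is the same at all points. Since $Y$ is connected, the holonomy is also the same for all local limits. Decompose the limits locally into a flat factor and nonflat irreducible factors.

**Step 2: nonflat factors $N$ of dimension at least three.** If $N$ is a proper factor, then $N\times\mathbb R$ is NIC. Hence
$$\sec(v,x)+\sec(v,y)\ge0\quad\text{for orthonormal }v,x,y\in TN. \tag{1}$$
So $\mathrm{Ric}_N\ge0$, and $\mathrm{Ric}_N(v,v)=0$ forces equality in (1) for all $x,y$.

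We claim that $\mathrm{scal}_N$ cannot vanish on an open set. If it did, $N$ would be Ricci-flat there. For a proper factor this follows from (1). If $N$ is the whole space, it follows from $\partial_t\mathrm{scal}=\Delta\mathrm{scal}+2|\mathrm{Ric}|^2$, because $\mathrm{scal}\ge0$ at nearby times. Then $N$ would be flat by (Q2), a contradiction.

Suppose $N$ has holonomy $SO(\dim N)$. Suppose there is a frame with zero isotropic curvature in $N$ (if $N$ is the whole space) or in $N\times\mathbb R$ (if $N$ is proper). By (Q1), there is a whole holonomy orbit of such frames at every nearby point. The holonomy average of $R_N$ is a positive constant times $\mathrm{scal}_N$ times the round curvature tensor. The round sphere, respectively the round cylinder, is PIC. Hence $\mathrm{scal}_N\equiv0$, a contradiction. So either $N$ is of kind (F2), or all local limits are PIC. In the latter case $g_i(t_0)$ is PIC for large $i$.

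Suppose $N$ has holonomy $U(m)$. The isotropic curvature of $(u,Ju,Jv,v)$ is $4(\sec(u,v)+\sec(u,Jv))$, which is four times an orthogonal bisectional curvature. The holonomy average of $R_N$ is a positive constant times $\mathrm{scal}_N$ times the Fubini–Study tensor. The same argument shows that $N$ is of kind (F3). If $N$ is proper, the equality case of (1) gives $\mathrm{Ric}_N>0$.

In all other cases, Berger's theorem and (Q2) show that $N$ is of kind (F4).

**Step 3: surface factors.** Pass to finite covers so that each factor is invariant. Let $\Sigma$ be a surface factor with curvature $K$, and put $\bar K=\int K\,d\mu$. By Lemma 1, solve $\Delta f=K-\bar K$.

Let $\nabla'$ and $\Delta'$ denote the gradient and Laplacian along the complement of $\Sigma$. The invariant function $\Delta'f$ is harmonic, hence constant. It is a divergence, so it vanishes. Integrating $\operatorname{div}(f\nabla'f)=|\nabla'f|^2$ gives $\nabla'f=0$.

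Thus $e^{2f}g_\Sigma$ is a metric on $\Sigma$, and its curvature is $e^{-2f}\bar K$. Make this change on every surface factor and transfer the resulting invariant metric to $M_i$. If all $\bar K\ge0$, the new sequence has type I or II.

Suppose some $\bar K<0$. Before the change, NIC gives $K+\sec(\sigma)\ge0$ for every plane $\sigma$ tangent to the complement of $\Sigma$. So the complement has positive sectional curvature at some point, and is therefore a single irreducible factor $N$. If $N$ is a surface, integration gives $\bar K_N\ge-\bar K>0$. The new sequence has type III. ∎

## 4. The simply connected case

**Proposition 3.** *Let $M_i^d$ be a regular sequence of simply connected manifolds of type I or II. Then, along a subsequence, $M_i$ is diffeomorphic to a model $\hat X/T_i$. The space $X$ has one irreducible factor for each nonflat factor of the local limits.*

*Proof.* The case $d\le2$ is trivial, since $S^2=S^3/S^1$. Assume $d\ge3$.

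**Step 1: torus bundles.** Replace $F_i$ and $Y$ by their universal covers, which have degree at most two. The lifted $\phi_i$ have connected fibres. The group $G=\mathrm{Spin}(d)$ acts on $F_i$ with quotient $M_i$. The action is free modulo a kernel $Z$ of order at most two.

The sheaf in (C2) now consists of global Killing fields. It is abelian, being a nilpotent subalgebra of a compact Lie algebra. The closure of the group it generates is a torus $A_i$ that commutes with $G$ and is transitive on each fibre. An element fixing a point fixes its fibre and acts trivially on the normal space, so it is the identity.

Thus $\phi_i$ is a principal $A_i$-bundle, of fixed rank $k$, and
$$\hat g_i=h_i+q_i(\theta_i,\theta_i).$$
Here $\theta_i$ is a connection and $q_i$ is a function on $Y$ with values in inner products on $\operatorname{Lie}A_i$. All these data are $G$-invariant.

Identify $\operatorname{Lie}A_i$ with $\mathbb R^k$ so that $q_i$ is standard at a base point. By (C1) and (C2), the second fundamental forms of the fibres and the integrability tensors are bounded in $C^\infty$. Hence $h_i^{\pm1}$, $q_i^{\pm1}$ and the curvature forms $\Omega_i$ are bounded in $C^\infty(Y)$.

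**Step 2: a fixed total space.** The group $H^2(Y;\mathbb Z)$ is free, say of rank $b$. Put $\mathbb T=\mathbb R^b/\mathbb Z^b$. Let $P\to Y$ be the principal $\mathbb T$-bundle whose Euler classes form a basis. The homotopy sequence shows that $\pi_1P=0$ and that $\pi_2P$ is finite.

Choose a connection $\theta$ with $G$-invariant curvature. Since $G$ is simply connected and semisimple, the moment map construction lifts its action to $P$. The lift preserves $\theta$ and commutes with $\mathbb T$.

Hodge theory for a fixed invariant metric on $Y$ gives
$$\Omega_i=L_i\,d\theta+d\beta_i.$$
The linear maps $L_i:\mathbb R^b\to\mathbb R^k$ are bounded, and the one-forms $\beta_i$ are $G$-invariant and bounded in $C^\infty$. So $(h_i,q_i,L_i,\beta_i)$ converges to some $(h,q,L,\beta)$.

On $P\times\mathbb R^k$ put $\psi_i=L_i\theta+\beta_i+dx$. Then $\theta_i-\psi_i$ is a flat connection on the pull-back of $F_i$ to this simply connected space. A parallel section is a submersion
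$$\Psi_i:P\times\mathbb R^k\to F_i\quad\text{over }Y,\qquad\Psi_i^*\theta_i=\psi_i.$$

This map is $G$-equivariant. Indeed, for $\xi\in\operatorname{Lie}G$, the functions $\psi_i(\xi)$ and $\theta_i(\xi)$ descend to $Y$, and both have differential $-\iota_\xi\Omega_i$. Their difference is therefore an $\mathrm{Ad}$-invariant linear function of $\xi$. It vanishes because $G$ is semisimple.

The identity $\Psi_i^*\theta_i=\psi_i$ also gives
$$\Psi_i(z\cdot\exp v,x)=\Psi_i(z,x)\cdot\exp(L_iv).$$
So $L_i$ integrates to a homomorphism $\mathbb T\to A_i$. The surjection $\pi_2Y\to\pi_1A_i$ factors through $\pi_1\mathbb T$. Hence this homomorphism is onto, its kernel $S_i$ is connected, and $F_i=P/S_i$.

By equivariance, the stabilizers of $G$ on $P$ lie in $Z$. The group $Z$ acts trivially on $Y$ and preserves $\theta$, so it acts on $P$ through elements of $\mathbb T$. Therefore
$$E=P/G$$
is a closed simply connected manifold with finite $\pi_2$. In particular $b_2(E)=0$. The torus $S_i$ acts on $E$ freely modulo a kernel of order at most two, and
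$$M_i\cong E/S_i. \tag{2}$$

**Step 3: a transverse metric on $E$.** Put $\mathfrak s=\ker L$ and $\mathbb R^s=(\operatorname{im}L)^\perp\subset\mathbb R^k$. On $P\times\mathbb R^s$,
$$\Psi_i^*\hat g_i\longrightarrow h+q(\psi,\psi),\qquad\psi=L\theta+\beta+dx.$$
The null directions of the limit are exactly those generated by $\mathfrak s$. The limit is positive definite on $G$-orbits by (C2). Hence $\mathfrak s$ acts locally freely on $E$.

Minimizing over lifts of tangent vectors, we obtain a semidefinite tensor $\bar g$ on $E\times\mathbb R^s$. It has rank $d$ and kernel $\mathfrak s$, and it is invariant under $\mathbb T\times\mathbb R^s$. It is the smooth limit of the pull-backs of the metrics of $M_i$. Thus $\bar g$ is a transverse metric for the foliation by $\mathfrak s$-orbits. Restricting to small transversals shows that it is locally isometric to the local limits.

Choose a $\mathbb T$-invariant $\mathfrak s$-valued connection form $\eta$ on $E$. The leaves are totally geodesic for $\bar g+|\eta|^2$. So (Q7) applies on $E\times(\mathbb R/\mathbb Z)^s$, and harmonic basic two-forms are parallel. We now remove the factor $\mathbb R^s$.

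In type I we claim that $s=0$. The classes $[dx_j]$ form a basis of the first basic cohomology. The transverse complex structure is globally defined and preserves harmonic one-forms, so $s$ is even. Suppose $s\ge2$. The nonzero class $[dx_1\wedge dx_2]$ has a parallel representative, which must be a nonzero multiple of the Kähler form $\omega$. Then $[\omega^2]=0$ in basic cohomology. This is impossible, since $\omega^2$ is parallel and nonzero.

In type II, the harmonic representatives $dx_j+df_j$ are parallel because $\mathrm{Ric}\ge0$. By averaging, we may take the $f_j$ to be $\mathbb T$-invariant functions on $E$. Restrict $\bar g$ to the graph $\{x_j+f_j=0\text{ for all }j\}\cong E$. This removes $s$ flat directions from the transverse geometry and leaves the other factors unchanged.

In both cases we now have a $\mathbb T$-invariant transverse metric $\bar g$ on $E$. It has no flat factor. Otherwise, since $\pi_1E=0$, there would be a global nonzero parallel basic one-form. Such a form would be exact and nowhere zero on the closed manifold $E$.

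So $\bar g$ is locally $N_1\times\dots\times N_p$, and the splitting is globally defined. Let $N_1,\dots,N_r$ be the factors that are Kähler, including the surfaces. Their Kähler forms $\omega_1,\dots,\omega_r$ are global and $\mathbb T$-invariant. They form a basis of the parallel basic two-forms.

**Step 4: $E$ is a Riemannian product.** Since $b_2(E)=0$, there are $\mathbb T$-invariant one-forms $\eta_\alpha$ with $d\eta_\alpha=2\omega_\alpha$. For $\xi\in\mathfrak s$, Cartan's formula shows that $\eta_\alpha(\xi)$ is constant. We claim that
$$(\eta_1,\dots,\eta_r):\mathfrak s\to\mathbb R^r\quad\text{is an isomorphism.} \tag{3}$$

Suppose $\sum c_\alpha\eta_\alpha$ vanishes on $\mathfrak s$. Then it is basic, so the parallel form $\sum c_\alpha\omega_\alpha$ is zero in basic cohomology. Hence all $c_\alpha=0$, which proves surjectivity.

For injectivity, add an invariant basic form to the connection $\eta$ so that $d\eta$ becomes harmonic, hence parallel. Then $d\eta=2\sum v_\alpha\omega_\alpha$ with $v_\alpha\in\mathfrak s$. The form $\eta-\sum v_\alpha\eta_\alpha$ is closed and invariant, so it is the differential of an invariant function. Evaluating on $\xi\in\mathfrak s$ gives $\xi=\sum v_\alpha\eta_\alpha(\xi)$. This proves (3).

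It follows that
$$g_E=\bar g+\eta_1^2+\dots+\eta_r^2$$
is a $\mathbb T$-invariant Riemannian metric. Locally choose a primitive $\lambda_\alpha$ of $2\omega_\alpha$ on $N_\alpha$, and write $\eta_\alpha=dz_\alpha+\lambda_\alpha$. By (3), the $z_\alpha$ complete the transverse coordinates to a coordinate system. In these coordinates,
$$g_E=\sum_{\alpha\le r}\big(g_{N_\alpha}+(dz_\alpha+\lambda_\alpha)^2\big)+\sum_{\alpha>r}g_{N_\alpha}.$$

This is a local product whose distributions are globally defined. By de Rham's theorem, $E=E_1\times\dots\times E_p$ with closed simply connected factors. For $\alpha\le r$, the factor $E_\alpha$ is Sasaki with transverse geometry $N_\alpha$. For $\alpha>r$, it is locally isometric to $N_\alpha$. The torus $\mathbb T$ acts on each factor and preserves these structures.

**Step 5: identifying the factors.** We show that $E_\alpha\cong\hat X_\alpha$, with $\mathbb T$ preserving a homogeneous metric.

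*(F1).* The metric $g_{N_\alpha}+t^2\eta_\alpha^2$ has Ricci eigenvalues $K-2t^2$ and $2t^2$, which are positive for small $t$. The Ricci flow preserves symmetries, so (Q3) gives an invariant round metric. Take $X_\alpha=\mathbb{CP}^1$.

*(F2).* Again (Q3) gives an invariant round metric. Take $X_\alpha$ to be a sphere.

*(F3).* By (Q5) and Hartogs' theorem, $\mathbb T$ acts holomorphically on $\mathbb C^{m+1}$, fixes $0$, and commutes with the linear radial flow. The map
$$z\mapsto\int_{\mathbb T}(d_0\gamma)^{-1}\gamma(z)\,d\gamma$$
intertwines the action with its linearization and has derivative $\mathrm{id}$ at $0$. It commutes with the radial flow, so it is a global biholomorphism. Diagonalize the linear action and the flow simultaneously. This identifies $E_\alpha$, the orbit space of the flow, with $S^{2m+1}$ carrying a linear action. Take $X_\alpha=\mathbb{CP}^m$.

*(F4).* If $\alpha>r$, then $E_\alpha$ is a non-Hermitian symmetric space by (Q4). If $\alpha\le r$, the transverse geometry is modelled on a compact Hermitian symmetric space $X_\alpha$. The developing map $E_\alpha\to X_\alpha$ is a submersion of closed simply connected manifolds, so its fibres are single closed Reeb orbits. It is therefore a principal circle bundle, with connection $\eta_\alpha$ of invariant curvature. Hence $E_\alpha=\hat X_\alpha$, and its metric is homogeneous.

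Thus $E\cong\hat X$. Finally,
$$\dim S_i=\dim\ker L_i\le\dim\ker L=r=b_2(X).$$
By (2), $M_i$ is a model. ∎

## 5. Arbitrary fundamental groups

**Proposition 4.** *Let $M_i^d$ be a regular sequence of type I, II or III. Then, along a subsequence, $\tilde M_i$ is diffeomorphic to a Euclidean space times a model.*

*Proof.* **Type I.** After passing to covers of degree at most two, transfer the complex structure to tensors $J_i$ with $\nabla J_i\to0$. Along a unit-speed geodesic $\gamma$ of fixed length, take $d-2$ parallel orthonormal fields $e_j$ that are initially orthogonal to $\gamma'$ and $J_i\gamma'$. They remain orthogonal to $J_i\gamma'$ up to $o(1)$.

Positivity of the orthogonal bisectional curvature gives $\sum_j\sec(\gamma',e_j)\ge c-o(1)$, with $c>0$ independent of the length. The second variation argument of Myers' theorem now bounds $\operatorname{diam}\tilde M_i$. Apply Proposition 3 to $\tilde M_i$.

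**Type II.** We use induction on $d$, the case $d\le2$ being trivial. We have $\mathrm{Ric}_{g_i}\ge-o(1)$. If $\pi_1M_i$ is finite, apply (Q6) and Proposition 3.

Otherwise, by (Q6) after rescaling, a cover of bounded degree has infinite nilpotent fundamental group. So we may assume $b_1(M_i)>0$ and $\operatorname{diam}M_i\le D$.

*Claim. There are finite covers $M_i'$ of bounded diameter that carry uniformly bounded closed one-forms representing nonzero integral classes.*

Fix a large constant $D'=D'(d,D)$. A surjection $\pi_1M_i\to\mathbb Z$ gives cyclic covers of degrees $2^j$. Their diameters tend to infinity and grow by a factor of at most four at each step. Choose $M_i'$ among them with diameter in $[D',4D']$.

For large $i$ we have $\mathrm{Ric}\ge-D'^{-2}$. Cheng's eigenvalue comparison then shows that the first nonzero eigenvalue of $M_i'$ satisfies $\lambda\le C(d)D'^{-2}$. Choose a complex eigenfunction $u$ with $\sup|u|=1$ that transforms under the deck group by a character $\chi$.

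For $v=\operatorname{Re}u$ and $v=\operatorname{Im}u$, apply Bochner's formula and the maximum principle to $|\nabla v|^2+2(\lambda+D'^{-2})v^2$. This gives
$$|\nabla u|\le C(d)/D'\le 1/(2D).$$
The function $|u|$ descends to $M_i$, so $|u|\ge\frac12$.

The character $\chi$ is nontrivial. Otherwise $u$ itself would descend and stay within $\frac12$ of a unit complex number, contradicting $\int u=0$.

Suppose $u/|u|=e^{\sqrt{-1}\,w}$ for a real function $w$. Each deck transformation changes $w$ by a constant. This constant is zero because the deck group is finite, so $\chi$ would be trivial. Hence $\frac1{2\pi}d\arg u$ is not exact, which proves the claim.

Let $\alpha_i$ be the harmonic representatives of these classes. Their mean squares are bounded. The mean value inequality under Ricci and diameter bounds [Li] then bounds $\sup|\alpha_i|$, and elliptic estimates in charts bound all derivatives.

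Bochner's formula shows that the average of $|\nabla\alpha_i|^2$ tends to zero. By Bishop–Gromov and interpolation, $\nabla\alpha_i\to0$ in $C^\infty$. Loops of bounded length generate $\pi_1M_i'$, and one of them has nonzero integer period. Hence $c\le|\alpha_i|\le C$ everywhere.

Integrating $\alpha_i$ gives a fibre bundle $M_i'\to\mathbb R/\mathbb Z$. Let $V_i$ be a component of a fibre. Then $\tilde M_i\cong\mathbb R\times\tilde V_i$, and the second fundamental form of $V_i$ tends to zero in $C^\infty$.

The flow of $\alpha_i^\sharp/|\alpha_i|^2$ embeds $V_i\times(-\frac12,\frac12)$, with differential and inverse differential uniformly bounded. So disjoint intrinsic unit balls in $V_i$ give disjoint balls of a fixed radius in $M_i'$. Bishop–Gromov bounds their number, and hence bounds $\operatorname{diam}V_i$.

Thus $V_i$ is a regular sequence. Its local limits are obtained from those of $M_i$ by removing one flat direction, so it has type II. The induction hypothesis completes this case.

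**Type III.** Killing fields on $\Sigma\times N$ preserve the splitting. So the algebra $\mathfrak n$ of (C3) projects to a nilpotent algebra $\mathfrak n_\Sigma$ of Killing fields on $\Sigma$, whose dimension is the same everywhere. We show that $\mathfrak n_\Sigma=0$.

If $\dim\mathfrak n_\Sigma\ge2$, then $\Sigma$ has constant negative curvature on an open set. This is impossible, since nilpotent subalgebras of $\mathfrak{sl}_2(\mathbb R)$ have dimension at most one.

Suppose $\mathfrak n_\Sigma$ is one-dimensional, locally spanned by $\xi$. Put $w=|\xi|^2+|\nabla\xi|^2>0$. Both $|\xi|^2/w$ and $V=\nabla\log w$ are unchanged when $\xi$ is rescaled, so they are invariant. By Lemma 1, solve $\Delta f=\operatorname{div}V$. The invariant function $e^f|\xi|^2/w$ has a positive maximum, and at that point
$$0\ge\Delta\log\big(e^f|\xi|^2/w\big)=\Delta\log|\xi|^2=-2K_\Sigma>0.$$
This contradiction shows that $\mathfrak n_\Sigma=0$.

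By (C3), the local projections to $\Sigma$ therefore descend to $Y$. Their compositions with $\phi_i$ are locally $SO(d)$-invariant. They define a codimension-two Riemannian foliation of $M_i$ with negative transverse curvature.

In charts, these foliations converge smoothly to the foliation by copies of $N$. So the leaves are complete and have $\mathrm{Ric}\ge c>0$. By Myers' theorem they are compact with finite fundamental group. Their universal covers, one leaf for each $i$, form a regular sequence $W_i$ of type II.

By Reeb stability, the leaf space is a closed negatively curved two-orbifold. Its universal cover is $\mathbb R^2$. The developing map $\tilde M_i\to\mathbb R^2$ is a Riemannian submersion for a complete bundle-like metric, so it is a fibre bundle. Hence $\tilde M_i\cong\mathbb R^2\times W_i$. Apply Proposition 3 to $W_i$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Suppose there are counterexamples $M_i$ of diameter $1$ with $\varepsilon_i\to0$. Apply Propositions 2 and 4, passing first to the oriented double covers if necessary. This changes only the constants. The PIC alternative concerns the Ricci flow of the lifted metric, so it descends. Thus a subsequence satisfies the conclusion, a contradiction. ∎

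**Proof of Theorem B.** Take a sequence of counterexamples as above. Shi's estimates give
$$|g_i(t)-g_i|\le Ct,\qquad|\nabla^{g_i(t)}-\nabla^{g_i}|\le C\sqrt t.$$
Choose $t_0$ small in terms of $n,\Lambda,\delta$. Then no sequence of proper nonzero subbundles of $T\tilde M_i$ can be $o(1)$-parallel for $g_i(t_0)$.

The local limits are therefore irreducible. If they were reducible and nonflat, transferring a nonflat factor on a finite cover would give such subbundles. If they were flat, then $\pi_1M_i$ would be infinite by (Q6) and Proposition 3. The forms $\alpha_i$ of Section 5 would then give such subbundles.

By Proposition 2, the limits are of kind (F3) or (F4). The diameters of $\tilde M_i$ are bounded, by the type I argument or by Myers' theorem. Apply the proof of Proposition 3 to $(\tilde M_i,g_i(t_0))$. There is no flat factor, so $s=0$ and $L$ is onto. Hence $\operatorname{Lie}S_i\to\mathfrak s$, and $\dim S_i=r\le1$.

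We claim that $S_i$ is constant along a subsequence. This is clear if $r=0$. If $r=1$, write $n=2m$ and choose $\xi_i\in\operatorname{Lie}S_i$ converging to the Reeb field of $\eta_1$. Let $\ell_i$ be the period of $\xi_i$ on $E$, and put $\zeta_i=\eta_1/\eta_1(\xi_i)$. Then $\zeta_i/\ell_i$ is a connection on the $\mathbb R/\mathbb Z$-bundle $E\to\tilde M_i$. Therefore
$$\ell_i^{-(m+1)}\int_E\zeta_i\wedge(d\zeta_i)^m\in\mathbb Z.$$
The integrals converge to $\int_E\eta_1\wedge(d\eta_1)^m\ne0$, so $\ell_i$ is bounded. The vectors $2\ell_i\xi_i\in\mathbb Z^b$ thus take finitely many values, which proves the claim.

Write $S_i=S$, so that $\operatorname{Lie}S=\mathfrak s$. Under the diffeomorphisms $E/S\cong\tilde M_i$, the metrics $g_i(t_0)$ converge smoothly to an irreducible NIC metric $\bar g$. By Ebin's theorem [E], the isometry group of any metric near $\bar g$ is conjugate into $\operatorname{Isom}(\bar g)$ by a diffeomorphism. Hence $M_i\cong(E/S)/\Gamma_i$ for a finite group $\Gamma_i$ of isometries of $\bar g$.

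By (Q4) and Seshadri's theorem for Kähler manifolds [Se1, Theorem 1.2], either $\bar g$ is symmetric or $E/S$ is biholomorphic to $\mathbb{CP}^m$. In the second case, $\Gamma_i$ acts by holomorphic or antiholomorphic maps. It is therefore conjugate into the maximal compact subgroup of the group of such maps, which is the Fubini–Study isometry group. In both cases $M_i$ satisfies the conclusion, a contradiction. ∎

For the remaining statements we use a standard construction (compare [HST, Lo]). Let a torus act locally freely on a closed manifold, with connection form $\theta$. Suppose the quotient orbifold has a metric $g_B$ with nonnegative curvature operator. The metrics
$$g_B+t^2|\theta|^2,\qquad t\to0, \tag{4}$$
have bounded diameter. By O'Neill's formulas, their curvature tensors converge uniformly to that of the product of $g_B$ with a flat factor.

**Proof of Corollary C.** A closed simply connected PIC manifold is a standard sphere [BT], which is a model. So Theorem A gives $M\cong\hat X/T$. The normal homogeneous metric associated with the full isometry group of the $T$-invariant homogeneous metric has $\sec\ge0$. It is $T$-invariant, so $M$ has a metric with $\sec\ge0$.

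Since $\hat X$ is simply connected with finite $\pi_2$, we have $b_2(M)=\dim T$. Thus $b_2(M)=0$ forces $M\cong\hat X$. For the converse, apply (4) to $\hat X\to X$. ∎

**Proof of Proposition D.** Let $M=(S^3\times S^5)/S^1$, where
$$\lambda\cdot(z_1,z_2,w)=(\lambda z_1,\lambda^2z_2,\lambda w).$$
The action is free, so $\pi_1M=0$ and $\pi_2M=\mathbb Z$.

The Hopf action on $S^5$ induces a locally free circle action on $M$. Its quotient is $\mathbb{CP}^1(1,2)\times\mathbb{CP}^2$. The weighted projective line $\mathbb{CP}^1(1,2)$ has positive curvature as a quotient of the round $S^3$. So (4) gives the required metrics.

The manifold $M$ is also an $S^3$-bundle over $\mathbb{CP}^2$ whose Euler class is twice a generator. Hence $H^4(M;\mathbb Z)=\mathbb Z/2$.

Suppose $M$ is homotopy equivalent to a $T^k$-bundle over a compact symmetric space $X$. Then $\pi_1X=0$ and $\pi_2X=\mathbb Z^{k+1}$. So $X$ has $k+1$ Hermitian factors, and $2(k+1)\le7-k$ gives $k\le1$.

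If $k=0$, then $X$ is $S^2\times S^5$ or $\mathbb{CP}^2\times S^3$. The only other candidate, $S^2\times SU(3)/SO(3)$, has torsion in $\pi_2$. Both remaining spaces have torsion-free cohomology, a contradiction.

If $k=1$, then $X=\mathbb{CP}^2\times\mathbb{CP}^1$. Write the Euler class as $ax+by$ in the standard generators. The Gysin sequence identifies $H^4(M;\mathbb Z)$ with the cokernel of
$$x\mapsto ax^2+bxy,\qquad y\mapsto axy.$$
This cokernel is infinite or has order $a^2$. It is never $\mathbb Z/2$. ∎
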